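\documentclass{article}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[body={152mm, 215mm}, a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{rmq}[thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\aug}{\mathfrak{a}}
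\newcommand{\psib}{\bar\psi}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{The Ceresa cycle and the Bloch--Kato conjecture\\ for the Fermat quartic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that the Ceresa cycle of the Fermat quartic has a non-zero $p$-adic \'etale Abel--Jacobi class for every prime $p$. We then place this class in an Euler system and show that it spans the Selmer group of the third cohomology of the Jacobian. This establishes the rank conjecture of Bloch and Kato, at all primes, for a newform of weight four and analytic rank one. The non-vanishing is obtained by showing that a trivial class would force an abelian Galois action on the homology of certain \'etale covers of the curve.
\end{abstract}

\section{Introduction}

Ceresa~\cite{ceresa} proved that a very general curve of genus at least three is not algebraically equivalent to its negative in its Jacobian. The first explicit example, found by Harris~\cite{harris}, was the Fermat quartic
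$$
C\colon\quad y^4=x^4+z^4 .
$$
Bloch~\cite{bloch} showed that the cycle $C-C^-$ on its Jacobian $J$ even has infinite order modulo algebraic equivalence, and he used it as a test case for extending the Birch and Swinnerton-Dyer conjecture to cycles of higher codimension. In the form given later by Bloch and Kato~\cite{bk}, the extended conjecture predicts that for every prime $p$ the \'etale Abel--Jacobi map on homologically trivial cycles
\begin{equation}\label{aj_eq}
\AJ_p\colon \CH^2(J)_0\otimes\QQ_p\longrightarrow H^1_f\bigl(\QQ,H^3(J_{\Qbar},\QQ_p(2))\bigr)
\end{equation}
is bijective, and that
\begin{equation}\label{rank_eq}
\dim_{\QQ_p} H^1_f\bigl(\QQ,H^3(J_{\Qbar},\QQ_p(2))\bigr)=\ord_{s=2}L\bigl(H^3(J),s\bigr).
\end{equation}
The right-hand side is $1$. The zero comes from a newform $g=q-22q^5-27q^9+18q^{13}+\cdots$ of weight $4$ and level $64$.

For newforms of analytic rank zero, the analogue of~\eqref{rank_eq} is a theorem of Kato~\cite{kato}. In analytic rank one and weight two it follows from the work of Gross, Zagier and Kolyvagin. Both halves of that work have been extended to higher weight, by Zhang~\cite{zhang} and Nekov\'a\v r~\cite{nekovar}, but the extensions do not meet. A point of infinite order has a non-zero $p$-adic Kummer class for every $p$, by the Mordell--Weil theorem. Chow groups in higher codimension are not known to be finitely generated, so a cycle of infinite order might have trivial class for almost all $p$. The general results in rank one and higher weight therefore assume some form of injectivity of the Abel--Jacobi map; see Longo and Vigni~\cite{lv} and Vigni~\cite{vigni}.

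Non-vanishing has been proved in two kinds of situation. One can fix $p$ and let the cycle vary in an anticyclotomic tower, as Burungale~\cite{burungale} and Castella and Hsieh~\cite{ch} do. Or one can fix the cycle and certify by a finite computation that it has infinite order, as in~\cite{bloch} and in the algorithm of Ellenberg, Logan and Srinivasan~\cite{els}. Neither method treats a fixed cycle at infinitely many primes. As far as we know, the rank equality had not been proved at infinitely many primes for any newform of weight greater than two and analytic rank one.

In this paper we prove~\eqref{rank_eq} and the surjectivity of~\eqref{aj_eq} for every prime, including the supersingular primes and $p=2$. Let $c_p=\AJ_p(C-C^-)$. Theorem~\ref{nonvanishing_thm} says that $c_p\neq0$ for all $p$, and Theorem~\ref{selmer_thm} says that
$$
H^1_f\bigl(\QQ,H^3(J_{\Qbar},\QQ_p(2))\bigr)=\QQ_p\cdot c_p .
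$$
We do not prove that $\CH^2(J)_0$ has rank one, nor the conjectural formula for the leading term of the $L$-function.

The new point is the proof that $c_p\neq0$. We put the homology groups of a tower of abelian \'etale $p$-covers of $C$ into one module over an Iwasawa algebra, and we expand this module at the trivial character. The expansion is an iterated extension of Hecke characters of $\QQ(i)$, of two types. The obstructions to separating the two types lie in Selmer groups attached to critical $L$-values. Kato's theorem kills all these groups except one, and the obstruction in that one comes from $c_p$. So if $c_p$ were zero, the whole module would be triangular. We could then specialise at characters of order $p$ and apply Faltings' semisimplicity theorem, to find that the Galois action on the homology of the corresponding covers is abelian. The geometry of these covers rules this out.

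Modules of this kind were introduced by Ihara~\cite{ihara}, and Coates and Kim~\cite{ck} studied their Galois cohomology for curves with CM Jacobian. Deducing a non-trivial extension from the irreducibility of a family goes back to Ribet~\cite{ribet}.

To bound the Selmer group we move $C$ in a pencil of quartics over the modular curve of level $4$. The Ceresa classes of the CM fibres form an Euler system. They behave like the generalised Heegner classes of Bertolini, Darmon and Prasanna~\cite{bdp1}, whose use for CM forms is developed in~\cite{bdp2}. The descent follows Kolyvagin~\cite{kolyvagin} and Nekov\'a\v r~\cite{nekovar}. We give it in full, because our representation is reducible and the usual Heegner hypothesis fails.

The introduction ends with the results we quote and with our notation. Section~\ref{characters_sec} contains the vanishing of the Selmer groups that we need. Section~\ref{alexander_sec} studies the Iwasawa module, and section~\ref{covers_sec} completes the proof that $c_p\neq0$. The Euler system is constructed in section~\ref{euler_sec} and used in section~\ref{descent_sec}. In section~\ref{lfunction_sec} we compare with the $L$-function.

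\subsection{Quoted results}\label{quoted_subsec}

Let $X$ be a smooth projective curve of genus at least $3$ over a number field $k$, with a rational base point. Let $I$ be the augmentation ideal in the completed group ring over $\ZZ_p$ of its geometric pro-$p$ fundamental group, and put $H=V_p\Jac(X)=(I/I^2)\otimes\QQ_p$. Besides standard facts on Galois cohomology, stable curves and complex multiplication, we use the following theorems. Each holds for every prime $p$.
\begin{enumerate}\renewcommand{\theenumi}{(Q\arabic{enumi})}\renewcommand{\labelenumi}{\theenumi}
\item\label{kato_q} (Kato~\cite[Theorem 14.2]{kato}.) Let $f$ be a newform of weight $w\geq2$ with rational coefficients, let $V_p(f)$ be its cohomological Galois representation, and let $1\leq r\leq w-1$. If $r\neq w/2$, or if $r=w/2$ and $L(f,r)\neq0$, then $H^1_f(\QQ,V_p(f)(r))=0$.
\item\label{hm_q} (Hain and Matsumoto~\cite[Theorem 3]{hm}.) The class of $(I/I^3)\otimes\QQ_p$, as an extension of $H$ by $(I^2/I^3)\otimes\QQ_p$, is a non-zero rational multiple of the image of $\AJ_p(X-X^-)$ under Johnson's split injection $(\bigwedge^3H)(-1)\to\Hom\bigl(H,(I^2/I^3)\otimes\QQ_p\bigr)$.
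\item\label{hodge_q} The representations $(I/I^n)\otimes\QQ_p$ are de Rham at the places above $p$ (D\'eglise and Nizio\l~\cite{dn}). At a place of good reduction of $X$ they are crystalline if the place is above $p$ (Olsson~\cite{olsson}), and unramified otherwise.
\item\label{faltings_q} (Faltings~\cite{faltings}.) The rational Tate module of an abelian variety over a number field is semisimple.
\end{enumerate}
In~\cite{hm} the result is phrased with the fundamental group modulo the third term of its lower central series. This is equivalent to~\ref{hm_q}, since $(I/I^3)\otimes\QQ_p$ is the direct sum of the Lie algebra of that quotient and of $\operatorname{Sym}^2H$.

\subsection{Notations}

We take $o=(0:1:1)$ as the base point of $C$. We put $K=\QQ(i)$ and $F=\QQ(\zeta_8)$. The absolute Galois group of a field $k$ is $G_k$, the cyclotomic character is $\varepsilon$, and $\tau\in G_\QQ$ is complex conjugation.

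Let $E$ be the curve $Y^2=X^3-4X$, of conductor $64$, and let $E'$ be the curve $Y^2=X^3+4X$, of conductor $32$. The second is isogenous to the quadratic twist of the first by $2$. It is classical that $L(E,1)$ and $L(E',1)$ are non-zero.

The Tate module $T=T_pE$ is free of rank one over $\OO=\ZZ[i]\otimes\ZZ_p$, and $G_\QQ$ acts on it semilinearly. We define $G_\QQ$-modules of rank two
$$
W=(T\otimes_\OO T)(-1),\qquad U=T\otimes_\OO W,\qquad V=U\otimes\QQ_p .
$$
Over $L=\QQ_p(i)$, the group $G_K$ acts on $T\otimes L$ through two characters $\psi$ and $\psib$, with $\psi\psib=\varepsilon$. We use the same letters for the corresponding Hecke characters and for their restrictions to $F$. The newform $g$ is the theta series of $\psi^3$, and $V=V_p(g)(2)$.

\section{Selmer groups of Hecke characters}\label{characters_sec}

A $p$-adic representation of $G_F$ will be called \textit{admissible} if it is unramified outside $2p$, de Rham above $p$, and crystalline above $p$ when $p$ is odd. This property passes to subquotients, duals and tensor products. The curve $C$ has good reduction outside $2$, so its representations $(I/I^n)\otimes L$ are admissible by~\ref{hodge_q}. A class in $H^1$ is admissible if the extension it defines is.

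\subsection{The place above $2$}

\begin{lem}\label{local_lem}
Let $\theta=\psi^a\psib^b$ with $a+b\geq1$. If $a+b=2$, assume that $(a,b)$ is $(2,0)$ or $(3,-1)$. Then every admissible class in $H^1(F,\theta)$ lies in $H^1_f(F,\theta)$.
\end{lem}
\begin{proof}
Only the condition at the unique place $v$ above $2$ needs a proof. We claim that the Hecke characters $\theta$ and $\varepsilon/\theta$ have non-trivial local components at $v$. This is clear for a character of non-zero weight. The remaining cases are $\varepsilon/\theta=\psib/\psi$ and $\varepsilon/\theta=(\psib/\psi)^2$, and it suffices to treat the second. For odd $\alpha\in\ZZ[i]$, the value of $\psi$ at $(\alpha)$ is $\alpha$ times a fourth root of unity. Hence $(\psib/\psi)^2$ is the everywhere unramified character $(\alpha)\mapsto(\bar\alpha/\alpha)^2$ of $K$. Its value at $1+i$ is $-1$. As $F/K$ is ramified at $1+i$, its value at $v$ is $-1$ too, and the claim follows.

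If $p$ is odd, then $H^0(F_v,\theta)$ and $H^2(F_v,\theta)$ vanish by the claim, and so does $H^1(F_v,\theta)$. If $p=2$, the quotient $H^1_g(F_v,\theta)/H^1_f(F_v,\theta)$ is dual to $D_{\rm cris}(\varepsilon/\theta)^{\varphi=1}$ by~\cite[\S3]{bk}, and this is zero by the claim.
\end{proof}

\subsection{Critical characters}

\begin{prop}\label{vanishing_prop}
Let $\theta$ be $\psi^a$ with $a\geq1$, or $\psi^a\psib^{-1}$ with $a\geq3$. Then every admissible class in $H^1(F,\theta)$ is zero.
\end{prop}
\begin{proof}
By Lemma~\ref{local_lem} we have to show that $H^1_f(F,\theta)=0$. By Shapiro's lemma, this group is the sum of the Selmer groups over $\QQ$ of the representations induced from the characters $\theta\nu$ of $G_K$, where $\nu$ runs over the two characters of $\Gal(F/K)$.

For $n\geq1$, the representation induced from $\psi^n\nu$ is $V_p(f)(n)\otimes L$, with $f$ a newform of weight $n+1$ having rational coefficients. So $\theta=\psi^a$ leads to $(w,r)=(a+1,a)$ in~\ref{kato_q}. This point is central only for $a=1$, when the $L$-values are $L(E,1)$ and $L(E',1)$. The character $\theta=\psi^a\psib^{-1}=\psi^{a+1}\varepsilon^{-1}$ leads to $(w,r)=(a+2,a)$, which is not central when $a\geq3$.
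\end{proof}

The missing character $\psi^2\psib^{-1}$ is a constituent of $V\otimes L$.

\subsection{The Jacobian}\label{jacobian_subsec}

The quotients of $C$ by the sign changes of $y$, $x$ and $z$ give an isogeny $J\to E\times E'\times E'$. In particular $J$ is isogenous to $E^3$ over $F$. Put $H=V_pJ$. Expanding the third exterior power gives
\begin{equation}\label{decomposition_eq}
H^3(J_{\Qbar},\QQ_p(2))=\bigl({\textstyle\bigwedge^3}H\bigr)(-1)\cong V\oplus(V_pE)^5\oplus(V_pE')^4 .
\end{equation}
The class $c_p$ is admissible by~\ref{hm_q} and~\ref{hodge_q}, so it lies in $H^1_f$ by Lemma~\ref{local_lem}. The Selmer groups of $V_pE$ and $V_pE'$ are zero by~\ref{kato_q}. From now on we therefore identify the Selmer group in~\eqref{aj_eq} with $H^1_f(\QQ,V)$.

\section{Galois action on the Alexander module}\label{alexander_sec}

\subsection{The module}

Let $\pi$ be the geometric pro-$p$ fundamental group of $(C,o)$, and let $I\subset\ZZ_p[[\pi]]$ be the augmentation ideal. As a $G_F$-module, $H\otimes L$ is the sum of three copies of $\psi$ and three copies of $\psib$. We identify the $\psi$-part with $L^3$, and we let $\Delta\subset L^3$ be the image of $\pi$ under the projection onto it. If $p$ splits in $K$, then $\Delta$ is free of rank $3$ over $\ZZ_p$. Otherwise the projection is injective on $T_pJ$, and $\Delta=T_pJ$. We put
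$$
\Lambda=\ZZ_p[[\Delta]]\qquad\text{and}\qquad M=I\otimes_{\ZZ_p[[\pi]]}\Lambda .
$$
The group $G_F$ acts on $\Lambda$, and semilinearly on $M$. Its normal subgroup $G_\infty=\Gal\bigl(\Qbar/F(E[p^\infty])\bigr)$ acts trivially on $H$ and on $\Lambda$.

Since $\pi$ is a surface group with six generators and one relation, $I$ has six generators and one relation. So $M=\Lambda^6/\Lambda r$ for a vector $r\in\Lambda^6$. For a character $\eta$ of $\Delta$ of finite order, the homology of $\pi$ with coefficients in $\eta$ is computed by the complex
\begin{equation}\label{complex_eq}
\bar L\xrightarrow{\ r(\eta)\ }\bar L^6\longrightarrow\bar L .
\end{equation}
Hence $H_1(\pi,\eta)$ is a $G_\infty$-stable subspace of $M\otimes_{\Lambda,\eta}\bar L$. If $\eta\neq1$, then $H_2(\pi,\eta)=0$ by Poincar\'e duality, and so $r(\eta)\neq0$.

\subsection{Expansion at the trivial character}

Let $R=L[[t_1,t_2,t_3]]$, with maximal ideal $\mm$, and let $G_F$ act on each $t_j$ through $\psi$. Sending $\delta=(\delta_1,\delta_2,\delta_3)\in\Delta$ to $\exp(\delta_1t_1+\delta_2t_2+\delta_3t_3)$ defines an equivariant ring homomorphism $\Lambda\to R$.

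\begin{lem}\label{injective_lem}
The map $\Lambda\to R$ is injective.
\end{lem}
\begin{proof}
An element of the kernel is a bounded measure on $\Delta$ which kills all polynomials in $\delta_1,\delta_2,\delta_3$. These polynomials separate the points of the compact set $\Delta$. By the non-archimedean Weierstrass theorem~\cite{kaplansky}, they are dense in the space of continuous functions from $\Delta$ to $L$. So the measure is zero.
\end{proof}

Note that the lemma also holds when $\Delta$ has rank $6$. For this reason the argument below does not depend on how $p$ decomposes in $K$.

Put $M_R=M\otimes_\Lambda R$ and $M_n=M_R/\mm^nM_R$. The representation $M_n$ is a quotient of $(I/I^{n+1})\otimes L$, so it is admissible. The graded piece $\mm^jM_R/\mm^{j+1}M_R$ is a quotient of $(\mm^j/\mm^{j+1})\otimes H$. It is therefore a direct sum $A_j\oplus B_j$, where $G_F$ acts on $A_j$ by $\psi^{j+1}$ and on $B_j$ by $\psi^j\psib$.

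\begin{prop}\label{triangular_prop}
Suppose that $c_p=0$. Then $(\sigma-1)^2=0$ on $M_R$ for all $\sigma\in G_\infty$.
\end{prop}
\begin{proof}
By~\ref{hm_q} the representation $(I/I^3)\otimes L$ is semisimple, and hence so is $M_2$. Multiplication by the monomials of degree $n-1$ exhibits
$$
D_n=\mm^{n-1}M_R/\mm^{n+1}M_R
$$
as a quotient of a sum of copies of $\psi^{n-1}\otimes M_2$. So $D_n$ is semisimple for all $n\geq1$.

We prove by induction on $n$ that there is an exact sequence of $G_F$-modules
\begin{equation}\label{triangular_eq}
0\longrightarrow\bigoplus_{j<n}B_j\longrightarrow M_n\longrightarrow\bigoplus_{j<n}A_j\longrightarrow0 .
\end{equation}
This is clear for $n=1$. Assume it for $n$. The module $M_{n+1}/B_n$ is an extension of $M_n$ by $A_n$. For $j<n$, its pull-back to the submodule $B_j\subset M_n$ is given by admissible classes in $H^1(F,\psi^{n+1-j}\psib^{-1})$. If $j\leq n-2$, these vanish by Proposition~\ref{vanishing_prop}. If $j=n-1$, the pull-back is a subquotient of $D_n$, so it splits as well.

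Thus $\bigoplus_{j<n}B_j$ lifts to a submodule of $M_{n+1}/B_n$. Let $B$ be the inverse image of this submodule in $M_{n+1}$. Then $B$ is an extension of $\bigoplus_{j<n}B_j$ by $B_n$, and $M_{n+1}/B$ is an extension of $\bigoplus_{j<n}A_j$ by $A_n$. Both extensions are given by admissible classes in the groups $H^1(F,\psi^{n-j})$ with $j<n$. They split by Proposition~\ref{vanishing_prop}, which gives~\eqref{triangular_eq} for $n+1$.

The group $G_\infty$ acts trivially on the outer terms of~\eqref{triangular_eq}. So $(\sigma-1)^2$ maps $M_R$ into $\bigcap_n\mm^nM_R$, which is zero by Krull's theorem.
\end{proof}

\subsection{Specialisation at characters of order $p$}

Let $X\to C_F$ be the pointed \'etale cover defined by the quotient $\pi\to\Delta/p\Delta$. It is defined over $F$, because the kernel of this quotient is stable under $G_F$.

\begin{cor}\label{trivial_cor}
If $c_p=0$, then $G_\infty$ acts trivially on $V_p\Jac(X)$.
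\end{cor}
\begin{proof}
Let $\sigma\in G_\infty$, and let $v\in\Lambda^6$ represent an element of $(\sigma-1)^2M$. By Proposition~\ref{triangular_prop}, the image of $v$ in $R^6$ is a multiple of $r$. By Lemma~\ref{injective_lem}, all $2\times2$ minors of the matrix $(v,r)$ vanish in $\Lambda$. If $\eta\neq1$ has finite order, then $r(\eta)\neq0$, so $v(\eta)$ is a multiple of $r(\eta)$. It follows from~\eqref{complex_eq} that $(\sigma-1)^2=0$ on $H_1(\pi,\eta)$. For $\eta=1$, the action of $\sigma$ on $H_1(\pi,\eta)$ is trivial.

Now $V_p\Jac(X)\otimes\bar L$ is the sum of the $H_1(\pi,\eta)$ over the characters $\eta$ of $\Delta/p\Delta$. So every element of $G_\infty$ acts unipotently on it. This action is also semisimple, by~\ref{faltings_q} and the normality of $G_\infty$ in $G_F$. By Kolchin's theorem it is trivial.
\end{proof}

\section{Covers of the Fermat quartic}\label{covers_sec}

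We now show that the conclusion of Corollary~\ref{trivial_cor} is false.

\subsection{The odd case}

Let $C_0$ be the stable reduction of $C$ over $\overline{\FF}_2$. Since $J$ has potentially good reduction, the components of $C_0$ are smooth and its dual graph is a tree.

\begin{lem}\label{bad_lem}
The curve $C_0$ has at least two components of positive genus.
\end{lem}
\begin{proof}
The leaves of the tree have positive genus, so it suffices to show that $C_0$ is not smooth. Suppose it is. Its $2$-rank is zero, as $E$ is potentially supersingular at $2$. The automorphism group $\mu_4^2\rtimes S_3$ of $C_{\Qbar}$ acts faithfully on $C_0$. The Deuring--Shafarevich formula for the normal subgroup $\mu_4^2$ reads
$$
-1=-16+\sum_j(16-l_j),
$$
where the $l_j\in\{1,2,4,8\}$ are the lengths of the non-free orbits. The only solution is a single such orbit, of length $1$. This point is then fixed by the whole group. But in characteristic $2$, the stabiliser of a point on a smooth curve has a normal Sylow $2$-subgroup, and a group with quotient $S_3$ does not.
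\end{proof}

\begin{lem}\label{odd_lem}
If $p$ is odd, then $G_\infty$ acts non-trivially on $V_p\Jac(X)$.
\end{lem}
\begin{proof}
Suppose the action is trivial. Inertia at $2$ acts on $T$ through a finite group, and hence it does so on $V_p\Jac(X)$. So $\Jac(X)$ has potentially good reduction above $2$.

The symplectic space $H^1(C_{\Qbar},\FF_p)$ is the orthogonal sum of the first cohomology groups of the components of $C_0$. Its subspace $\Hom(\Delta,\FF_p)$ is the whole space if $p$ is inert. If $p$ splits, this subspace is Lagrangian, because the kernel of $T_pJ\to\Delta$ is saturated, isotropic and of rank $3$. In both cases it has non-zero projection to each non-zero orthogonal summand. A vector space is not the union of two proper subspaces. So Lemma~\ref{bad_lem} provides an $\eta\in\Hom(\Delta,\FF_p)$ which is non-trivial on two components.

The cyclic cover $C_\eta$ defined by $\eta$ extends to an \'etale cover of the stable model of $C$. If $C_0$ has $n$ components, the special fibre of this cover has $p(n-1)$ nodes and at most $p(n-2)+2$ components. The first Betti number of its dual graph is thus at least $p-1$, and $\Jac(C_\eta)$ does not have potentially good reduction. This is a contradiction, since $X$ covers $C_\eta$.
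\end{proof}

\subsection{The case $p=2$}

\begin{lem}\label{two_lem}
If $p=2$, then $G_\infty$ acts non-trivially on $V_2\Jac(X)$.
\end{lem}
\begin{proof}
The equality $(x^2:y^2:z^2)=(2t:1+t^2:1-t^2)$ defines a map $t\colon C\to\mathbb P^1$ with group $(\ZZ/2\ZZ)^2$. It is branched at $0$, $\infty$, $\pm1$ and $\pm i$. By Abhyankar's lemma, adjoining $\sqrt{t^5-t}$ gives an \'etale cover of $C$. Since $\Delta=T_2J$, it follows that $X_{\Qbar}$ covers the Bolza curve $v^2=t^5-t$. The Jacobian of the latter is geometrically isogenous to the square of an elliptic curve $E''/\QQ$ with complex multiplication by $\QQ(\sqrt{-2})$.

Suppose that $G_\infty$ acts trivially on $V_2\Jac(X)$. Then it acts on $V_2E''$ through a finite group. So does the commutator subgroup of $G_K$, because $F(E[2^\infty])$ is abelian over $K$. On the other hand, $G_F$ acts on $V_2E''$ through an open subgroup of $\ZZ_2[\sqrt{-2}]^\times$. Choose an element of $G_F$ acting by a unit $\alpha$ such that $\bar\alpha/\alpha$ has infinite order. Its commutator with an element of $G_K\setminus G_F$ acts by $(\bar\alpha/\alpha)^{\pm1}$, which is a contradiction.
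\end{proof}

Corollary~\ref{trivial_cor} and Lemmas~\ref{odd_lem} and~\ref{two_lem} give our first main result.

\begin{thm}\label{nonvanishing_thm}
For every prime $p$, the class $c_p\in H^1_f(\QQ,V)$ of the Ceresa cycle of the Fermat quartic is non-zero.
\end{thm}

\section{An Euler system of Ceresa classes}\label{euler_sec}

In this section $p$ is odd. Put $N=T\otimes_{\ZZ_p}W$. The involution $i\otimes i$ commutes with $G_\QQ$, and its eigenspaces for $-1$ and $+1$ give a decomposition
$$
N=U\oplus U'
$$
into modules of rank two. We let $\OO$ act on $N$ through the first factor.

\subsection{A pencil over the modular curve of level $4$}

Let $Y=\Spec\ZZ\bigl[\tfrac12,u,\tfrac1{u(u^4-1)}\bigr]$. Over $Y$ we consider the smooth curves
$$
\mathcal C\colon\ y^4=(x^2-u^2z^2)(x^2-u^{-2}z^2)\qquad\text{and}\qquad\E\colon\ v^2=(x^2-u^2)(x^2-u^{-2}),
$$
with base points $(0:1:1)$ and $(0,1)$. Over $\mathbb C$, the first is the family studied in~\cite{hs}. The fibres at the point $P_1\in Y(F)$ given by $u=\zeta_8$ are $C_F$ and $E_F$.

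The curve $\E$ is the universal elliptic curve of level $4$, see~\cite{shioda}. We recall the precise statement. The points $Q_1=(u,0)$ and $Q_2=(1,i(u-u^{-1}))$ form a basis of $\E[4]$, and the conjugate of $Q_1+Q_2$ is $-(Q_1+Q_2)$. So $Y$ maps to the fine moduli scheme of elliptic curves with a point of order $4$ and a complementary cyclic subgroup of order $4$. The complex points of this scheme form the quotient of the upper half plane by $\Gamma(4)$. Both schemes are normal, and finite of degree $24$ over the $j$-line, since the Legendre parameter of $\E$ is $(u^2-1)^2/(u^2+1)^2$. Hence the map is an isomorphism. We write $\T$ for the $p$-adic Tate module of $\E$.

The quotient of $\mathcal C$ by the sign change of $y$ is $\E$. The quotients by the sign changes of $x$ and of $z$ are both given by $w^2=y^4+b^2$, where $b=(u^2-u^{-2})/2$. Their Jacobian is the quadratic twist of $E$ by $b$, so the tensor product of their Tate modules is the constant sheaf $T\otimes T$. The three quotient maps therefore give a morphism
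$$
\bigl({\textstyle\bigwedge^3}T_p\Jac(\mathcal C)\bigr)(-1)\longrightarrow\T\otimes(T\otimes T)(-1)\longrightarrow\T\otimes W,
$$
which is surjective after inverting $p$. Applying it to the Abel--Jacobi class of the relative cycle $\mathcal C-\mathcal C^-$, we obtain a class
$$
\Xi\in H^1\bigl(Y[1/p],\T\otimes W\bigr).
$$

For a prime $\ell\nmid2p$, let $\mathrm T_\ell$ be the Hecke operator on $H^1(Y_\QQ,\T\otimes W)$. It pulls a class back along the map $(\E,D)\mapsto\E/D$, where $D$ is a subgroup of order $\ell$, then applies the dual isogeny to the coefficients, and takes the trace over $D$.

\begin{lem}\label{hecke_lem}
If $\ell\equiv3\pmod4$, then $\mathrm T_\ell\,\Xi=0$.
\end{lem}
\begin{proof}
The sheaf $\T/p$ has no non-zero sections over $Y_{\Qbar}$. Hence $H^1(Y_{\Qbar},\T)\otimes W$ is torsion-free, and $H^1(Y_\QQ,\T\otimes W)$ injects into its Galois invariants. So we may work over $\Qbar$ and invert $p$.

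An open subgroup of $G_\QQ$ acts on the boundary cohomology of $\T\otimes\QQ_p$ through a power of $\varepsilon$, whereas the constituents of $W\otimes L$ are $(\psi/\psib)^{\pm1}$. Thus $\Xi$ lies in the tensor product of $W$ with the parabolic cohomology. By the Eichler--Shimura isomorphism, the action of $\mathrm T_\ell$ on the latter is determined by its action on $S_3(\Gamma(4))$. This space is spanned by
$$
q^{1/4}\prod_{n\geq1}(1-q^n)^6 .
$$
Only powers $q^{n/4}$ with $n\equiv1\pmod4$ occur in this form, so its eigenvalue at $\ell$ is zero.
\end{proof}

\subsection{The CM fibres}

From now on $\ell$ denotes a prime with $\ell\equiv3\pmod4$ and $\ell\neq p$, and $n$ denotes a square-free product of such primes. For each $\ell$ we fix a subgroup $D_\ell\subset E(\Qbar)$ of order $\ell$. Let $D_n$ be the sum of the $D_\ell$ for $\ell\mid n$, let $K_n$ be its field of definition over $K$, and put $F_n=FK_n$.

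Inertia at $\ell$ acts on $E[\ell]$ through the full group $(\ZZ[i]/\ell)^\times$. So $G_\ell=\Gal(K_\ell/K)$ is cyclic of order $\ell+1$, and $K_\ell/K$ is totally ramified at $\ell$ and unramified outside $2\ell$. Both $\Gal(K_n/K)$ and $\Gal(F_n/F)$ are equal to $\prod_{\ell\mid n}G_\ell$. If $q\equiv3\pmod4$ is a prime, the Frobenius of $K$ at $q$ acts as $-q$ on the torsion points of $E$ of order prime to $q$. Hence $q$ splits completely in $F_n/K$ when $q\nmid n$.

Let $P_n\in Y(F_n)$ be the point given by $E/D_n$ with the level structure induced from $P_1$. It is integral outside $2$, because its $j$-invariant is integral. The dual isogeny identifies the Tate module of $E/D_n$ with $T$, and we define
$$
\xi_n=P_n^*\,\Xi\in H^1(F_n,N),\qquad y_n=\Cor_{F_n/K_n}\xi_n\in H^1(K_n,N).
$$

Let $w$ be a place of $\Qbar$ above $\ell$, and let $\Fr_w\in G_\QQ$ be an arithmetic Frobenius. Then $\Fr_w^2$ acts as $-\ell$ on $T$ and trivially on $W$. Consider a class $y$ with values in $N$, over a field whose residue field at $w$ is $\FF_{\ell^2}$. If $y$ is unramified at $w$, its value at Frobenius is a well-defined element $y(w)\in N/(\ell+1)N$. We use the same notation for other coefficient modules on which $\Fr_w^2$ acts as $-\ell$. Finally we put
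$$
\Phi_w=1\otimes\Fr_w\in\operatorname{Aut}(N).
$$
This automorphism anticommutes with $i\otimes i$, so it exchanges $U$ and $U'$.

\begin{prop}\label{euler_prop}
The classes $y_n$ have the following properties.
\begin{enumerate}\renewcommand{\theenumi}{(\roman{enumi})}\renewcommand{\labelenumi}{\theenumi}
\item\label{finite_item} The class $y_n$ is unramified outside $2p$, and it lies in $H^1_f$ at the places above $p$.
\item\label{norm_item} If $\ell\nmid n$, then $\Cor_{K_{n\ell}/K_n}y_{n\ell}=0$.
\item\label{congruence_item} If $\ell\nmid n$ and $w\mid\ell$, then $y_{n\ell}(w)=-\Phi_w\,y_n(w)$.
\item\label{bottom_item} The image of the $U$-component of $y_1$ in $H^1(K,V)$ is $\alpha c_p$, for some $\alpha\in\OO[1/p]^\times$.
\end{enumerate}
\end{prop}
\begin{proof}
The class $\xi_n$ is unramified outside $2p$ because $P_n$ is integral. It is also an image of the Ceresa class of a curve with good reduction above $p$. So~\ref{finite_item} follows from~\ref{hm_q} and~\ref{hodge_q}.

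The group $\Gal(F_{n\ell}/F_n)$ permutes the subgroups of order $\ell$ of $E/D_n$ simply transitively. Hence $\Cor_{F_{n\ell}/F_n}\xi_{n\ell}=P_n^*(\mathrm T_\ell\,\Xi)$, and~\ref{norm_item} follows from Lemma~\ref{hecke_lem}.

The curve $E/D_n$ is supersingular at $w$. So the isogeny $E/D_n\to E/D_{n\ell}$ reduces to the Frobenius isogeny, and $P_{n\ell}$ reduces to the Frobenius conjugate of the reduction of $P_n$. View $\Xi$ as a torsor over $Y_{\FF_\ell}$. Frobenius maps its fibre over the reduction of $P_n$ to its fibre over the reduction of $P_{n\ell}$. This map commutes with $\Fr_w^2$, and on the coefficients it is the Frobenius isogeny tensored with $\Fr_w$. Composing with the dual isogeny, we get
$$
\xi_{n\ell}(w)=\ell\,\Phi_w\,\xi_n(w)=-\Phi_w\,\xi_n(w).
$$
The prime $\ell$ splits in $F/K$, and $\Phi_{\sigma w}=\sigma\Phi_w\sigma^{-1}$ for $\sigma\in G_K$. So the relation is preserved by corestriction, which gives~\ref{congruence_item}.

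The $U$-component of $\xi_1$ is the image of the Ceresa class of $C$ under a $G_F$-equivariant surjection $(\bigwedge^3H)(-1)\to V$. We have $\Hom_{G_F}(V_pE,V)=0$ and $\End_{G_F}(V)=\OO[1/p]$. By~\eqref{decomposition_eq}, this component is therefore $c_p$ times an element of $\OO[1/p]^\times$. Such an element commutes with $G_K$, so corestriction to $K$ only multiplies the class by $2$. This proves~\ref{bottom_item}.
\end{proof}

\section{Descent}\label{descent_sec}

We keep the assumption that $p$ is odd until the proof of Theorem~\ref{selmer_thm}. We fix $m\geq1$, and we only use primes $\ell$ such that $p^m$ divides $\ell+1$.

\subsection{Derived classes}

For each $\ell$ we choose a place $w\mid\ell$, and a generator of tame inertia at $w$. Let $\sigma_\ell$ be the image of this generator in $G_\ell$. The \textit{residue} $\partial_\ell\kappa$ of a class $\kappa$ over $K$, with values in a $p$-primary module unramified at $\ell$, is its value at this generator. Let $\aug_\ell$ be the augmentation ideal of $\ZZ_p[G_\ell]$. We map it onto the trivial module $\ZZ/p^m\ZZ$ by sending $\sigma_\ell-1$ to $1$.

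\begin{lem}\label{derivative_lem}
Let $Z$ be a $G_K$-module which is free of finite rank over $\ZZ_p$, is unramified at $\ell$, and on which $\Fr_w^2$ acts as $-\ell$. Let $y\in H^1(K_\ell,Z)=H^1(K,Z\otimes\ZZ_p[G_\ell])$. Suppose that $y$, as a class over $K_\ell$, is unramified at $w$ and has trivial corestriction to $K$. Then $y$ comes from a unique class $\tilde y\in H^1(K,Z\otimes\aug_\ell)$. The image of $\tilde y$ in $H^1(K,Z/p^m)$ has residue $y(w)$ modulo $p^m$.
\end{lem}
\begin{proof}
Corestriction is induced by the augmentation map. The decomposition group of $K$ at $w$ has no invariants in $Z$. So $\tilde y$ exists, and it is unique both globally and locally.

Let $z\in Z$ lift $y(w)$, and let $a$ be the unramified cocycle on this decomposition group with $a(\Fr_w^2)=z$. Locally, $y$ is represented by the cocycle
$$
\sigma\longmapsto a(\sigma)\otimes\sum_{\gamma\in G_\ell}\gamma\ +\ (\sigma-1)(z\otimes1).
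$$
Its augmentation is the unramified cocycle with value $(\ell+1)z+(-\ell-1)z=0$ at Frobenius. So it takes values in $Z\otimes\aug_\ell$ and represents $\tilde y$. Its value at the generator of tame inertia is $z\otimes(\sigma_\ell-1)$.
\end{proof}

Let $\ell_1\neq\ell_2$ be two primes, with places $w_1$ and $w_2$, and put $n=\ell_1\ell_2$. The lemma gives a class $\tilde y_{\ell_1}\in H^1(K,N\otimes\aug_{\ell_1})$. By Proposition~\ref{euler_prop}, its image $\kappa_1\in H^1(K,N/p^m)$ satisfies
\begin{equation}\label{residue1_eq}
\partial_{\ell_1}\kappa_1=-\Phi_{w_1}\,y_1(w_1).
\end{equation}
In the same way, $y_n$ comes from a unique class $y'\in H^1(K_{\ell_2},N\otimes\aug_{\ell_1})$. The corestriction of $y'$ to $K$ lifts $\Cor_{K_n/K_{\ell_1}}y_n=0$, so it is zero. The decomposition group at $w_2$ acts trivially on $\ZZ_p[G_{\ell_1}]$, and $\aug_{\ell_1}$ is a direct summand of it as a $\ZZ_p$-module. Hence $y'$ is unramified at $w_2$. Applying Proposition~\ref{euler_prop}\,\ref{congruence_item} at all conjugates of $w_2$, we also get $y'(w_2)=-\Phi_{w_2}\tilde y_{\ell_1}(w_2)$.

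So we can apply the lemma to $Z=N\otimes\aug_{\ell_1}$ and $y'$. We obtain a class $\tilde y_n\in H^1(K,N\otimes\aug_{\ell_1}\otimes\aug_{\ell_2})$ lifting $y_n$, whose image $\kappa_2\in H^1(K,N/p^m)$ satisfies
\begin{equation}\label{residue2_eq}
\partial_{\ell_2}\kappa_2=-\Phi_{w_2}\,\kappa_1(w_2).
\end{equation}

\subsection{The local conditions}

The determinant gives a perfect alternating pairing $U\times U\to\ZZ_p(1)$. We write $\langle\cdot,\cdot\rangle_v$ for the local Tate pairing that it induces on the cohomology of $U/p^m$ at a place $v$ of $K$. Let $\kappa$ be the $U$-component of $\kappa_2$.

\begin{lem}\label{orthogonal_lem}
Let $d\in H^1_f(K,U)$. Then $\langle\kappa,d\rangle_v=0$ for all places $v\nmid\ell_1\ell_2$.
\end{lem}
\begin{proof}
Write $\aug=\aug_{\ell_1}\otimes\aug_{\ell_2}$ and $G=\Gal(K_n/K)$. Then $\aug$ is a direct summand of $\ZZ_p[G]$ as a $\ZZ_p$-module.

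If $v\nmid2p$, inertia at $v$ acts trivially on $\ZZ_p[G]$. So $\tilde y_n$ is unramified at $v$, as $y_n$ is. The class $d$ is unramified too, and the pairing vanishes.

If $v\mid2$, inertia acts on $T$ through a non-trivial subgroup of $\mu_4$. Some element of wild inertia then acts as $-1$ on $U$, and the local cohomology of $U/p^m$ is zero.

If $v\mid p$ and $p$ is inert, then $v$ splits completely in $K_n$. By Proposition~\ref{euler_prop}\,\ref{finite_item}, the localisation of the $U$-component of $\tilde y_n$ lies in $H^1_f\otimes\aug$. So $\kappa$ is locally the reduction of an element of $H^1_f$. This subgroup is isotropic by~\cite[Proposition 3.8]{bk}.

If $v\mid p$ and $p$ splits, then $U$ is the sum of two $G_K$-stable lines $U_2$ and $U_{-1}$, on which inertia at $v$ acts by $\varepsilon^2$ and $\varepsilon^{-1}$. Let $k$ be a finite unramified extension of $\QQ_p$. Then $H^1_f(k,U_{-1}\otimes\QQ_p)=0$ by the dimension formula, and $H^1(k,U_{-1})$ is torsion-free because $p$ is odd. So the $U_{-1}$-components of $d$ and of $y_n$ are locally trivial above $v$. The same holds for $\tilde y_n$, since $U_{-1}\otimes(\ZZ_p[G]/\aug)$ has no invariants under inertia. Thus $\kappa$ and $d$ both come locally from the isotropic line $U_2/p^m$.
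\end{proof}

\subsection{The choice of primes}

Let $\Omega=K(E[p^m])$, and let $A$ be $U$ or $U'$. We write $A^\pm$ for the eigenspaces of $\tau$. They have rank one, and multiplication by $i$ exchanges them. A class $x\in H^1(\QQ,A/p^m)$ restricts to a homomorphism on $G_\Omega$, and we define
$$
h_x\colon G_\Omega\longrightarrow A^+/p^m,\qquad h_x(\sigma)=(1+\tau)\,x(\sigma).
$$
The cocycle relation gives $x\bigl((\tau\sigma)^2\bigr)=h_x(\sigma)$. Given $\sigma\in G_\Omega$ and finitely many classes $x$, we can apply Chebotarev's theorem to $\tau\sigma$. It provides infinitely many primes $\ell\equiv-1\pmod{4p^m}$, each with a place $w$, such that
\begin{equation}\label{chebotarev_eq}
x(w)=h_x(\sigma)
\end{equation}
for all these classes.

\begin{lem}\label{image_lem}
The order of the image of $h_x$ is equal to the order of $x$. If the reductions of $x$ and $x'$ are linearly independent in $H^1(\QQ,A/p)$, then $(h_x,h_{x'})$ maps $G_\Omega$ onto $(A^+/p^m)^2$.
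\end{lem}
\begin{proof}
Since $E$ has good reduction at $p$, the action on $T$ gives a surjection $G_K\to\OO^\times$. An element mapping to $i$ acts on $A$ as $\pm i$. Together with $\tau$, it generates the full matrix algebra $\End_{\ZZ_p}(A)$. Its square is central in $\Gal(\Omega/\QQ)$ and acts as $-1$. So restriction to $G_\Omega$ is injective on $H^1(\QQ,A/p^j)$ for $j\leq m$.

The image of $G_\Omega$ under $r$ classes is a $G_\QQ$-submodule of $(A/p^m)^r$. It is therefore of the form $A\otimes S$, for a subgroup $S$ of $(\ZZ/p^m\ZZ)^r$. For $r=1$, injectivity shows that $S$ has the same order as $x$. For $r=2$, a proper subgroup $S$ would give a linear relation between the reductions of $x$ and $x'$.
\end{proof}

\subsection{Global duality}

\begin{thm}\label{selmer_thm}
For every prime $p$, we have $H^1_f(\QQ,V)=\QQ_p\cdot c_p$.
\end{thm}
\begin{proof}
By Theorem~\ref{nonvanishing_thm}, it is enough to show that the dimension is at most one.

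Suppose first that $p=2$. Let $\mathcal G$ be the Galois group of the maximal extension of $K$ unramified outside $2$. The ring $\ZZ[i,1/2]$ has trivial Picard group and trivial Brauer group, so $H^2(\mathcal G,\FF_2)=0$. The group $\mathcal G$ acts on $U$ through the pro-$2$ group $\OO^\times$, and d\'evissage gives $H^2(\mathcal G,V)=0$. By Tate's Euler characteristic formula, $H^1(\mathcal G,V)$ has dimension $2$ over $\QQ_2$. Multiplication by $i$ exchanges the two eigenspaces of $\tau$ on it. So the invariant eigenspace, which contains $H^1_f(\QQ,V)$, has dimension one.

Now let $p$ be odd, and suppose that the dimension is at least two. The groups $H^1(\QQ,U)$ and $H^1(K,U)$ are torsion-free, and $H^1_f(\QQ,U)$ is saturated in the first. So we can choose $c,d\in H^1_f(\QQ,U)$ with linearly independent images in $H^1(\QQ,U/p)$ and with $\QQ_pc=\QQ_pc_p$. By Proposition~\ref{euler_prop}\,\ref{bottom_item}, there is an $e\geq0$ such that $p^ec$ is an $\OO$-multiple of the $U$-component of $y_1$. We take $m=e+1$.

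By Lemma~\ref{image_lem} and~\eqref{chebotarev_eq}, we can choose $\ell_1$ and $w_1$ such that $d(w_1)=0$ in $U/p^m$, while $c(w_1)$ has order $p^m$ there. Then the $U$-component of $y_1(w_1)$ is non-zero modulo $p^m$. Since $\Phi_{w_1}$ exchanges $U$ and $U'$, equation~\eqref{residue1_eq} shows that the $U'$-component $\kappa_1'$ of $\kappa_1$ is non-zero.

Decomposing under $\tau$, we write $\kappa_1'=x+ix'$ with $x,x'\in H^1(\QQ,U'/p^m)$. By Lemma~\ref{image_lem}, the kernel of $(h_x,h_{x'})$ and the kernel of $p^{m-1}h_d$ are proper subgroups of $G_\Omega$. Choose $\sigma$ outside their union, and choose $\ell_2\neq\ell_1$ and $w_2$ such that~\eqref{chebotarev_eq} holds for $x$, $x'$ and $d$. Then
$$
\kappa_1'(w_2)=h_x(\sigma)+i\,h_{x'}(\sigma)\neq0,
$$
because the two terms lie in different eigenspaces of $\tau$. By~\eqref{residue2_eq}, the $U$-component $\kappa$ of $\kappa_2$ satisfies $\partial_{\ell_2}\kappa\neq0$. Moreover $d(w_2)$ generates $U^+/p^m$, so that $d(w_2)$ and $i\,d(w_2)$ generate $U/p^m$.

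We apply the global reciprocity law over $K$ to the cup products of $\kappa$ with $d$ and with $id$. The terms at $\ell_1$ vanish, as $d$ is locally trivial modulo $p^m$ there. The terms at $v\nmid\ell_1\ell_2$ vanish by Lemma~\ref{orthogonal_lem}. Hence the terms at $\ell_2$ vanish too. Since $d$ is unramified at $\ell_2$, these are, up to a unit, the pairings of $\partial_{\ell_2}\kappa$ with $d(w_2)$ and with $i\,d(w_2)$. It follows that $\partial_{\ell_2}\kappa=0$, which is a contradiction.
\end{proof}

\section{The $L$-function}\label{lfunction_sec}

By~\eqref{decomposition_eq} we have
$$
L\bigl(H^3(J),s\bigr)=L(g,s)\,L(E,s-1)^5\,L(E',s-1)^4,
$$
and the last two factors do not vanish at $s=2$. The order of $L(g,s)$ is well known. We include a short verification.

\begin{lem}\label{analytic_lem}
The function $L(g,s)$ has a simple zero at $s=2$.
\end{lem}
\begin{proof}
It vanishes there, by Theorem~\ref{nonvanishing_thm} and~\ref{kato_q}. Write $g=\sum a_nq^n$. Then $a_n=0$ unless $n\equiv1\pmod4$, and $|a_n|\leq2n^2$. Put $x_n=\pi n/4$. As the level is $64$, the completed $L$-function is
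$$
L^*(s)=\sum_na_n\int_1^\infty e^{-x_ny}\bigl(y^s\pm y^{4-s}\bigr)\frac{dy}y,
$$
where $\pm$ is the sign of the functional equation. If the sign were $+$, we would get
$$
\frac{\pi^2}{32}L^*(2)=\sum_n\frac{a_n}{n^2}(1+x_n)e^{-x_n}>0.8-0.3>0,
$$
where we have separated the term $n=1$ from the terms $n\geq5$. So the sign is $-$. With $E_1(x)=\int_1^\infty e^{-xy}\,dy/y$, which lies between $0$ and $e^{-x}/x$, we then find
$$
\frac{\pi^2}{32}(L^*)'(2)=\sum_n\frac{a_n}{n^2}\bigl(e^{-x_n}+E_1(x_n)\bigr)>0.4-0.1>0.
$$
So the zero is simple.
\end{proof}

Combining this with Theorems~\ref{nonvanishing_thm} and~\ref{selmer_thm} and with section~\ref{jacobian_subsec}, we obtain the result announced in the introduction.

\begin{thm}\label{main_thm}
Let $J$ be the Jacobian of the Fermat quartic $y^4=x^4+z^4$ over $\QQ$. For every prime $p$, the Abel--Jacobi map~\eqref{aj_eq} is surjective, its target is spanned by the class of the Ceresa cycle, and
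$$
\dim_{\QQ_p}H^1_f\bigl(\QQ,H^3(J_{\Qbar},\QQ_p(2))\bigr)=\ord_{s=2}L\bigl(H^3(J),s\bigr)=1 .
$$
In particular $\dim_{\QQ_p}H^1_f(\QQ,V_p(g)(2))=\ord_{s=2}L(g,s)=1$ for every prime $p$.
\end{thm}

\begin{cor}
For every prime $p$, the Tate--Shafarevich group in the sense of~\cite{nekovar}, that is the cokernel of
$$
\CH^2(J)_0\otimes\QQ_p/\ZZ_p\longrightarrow H^1_f\bigl(\QQ,H^3(J_{\Qbar},\QQ_p/\ZZ_p(2))\bigr),
$$
is finite.
\end{cor}
\begin{proof}
The target is cofinitely generated, and its divisible part is the image of the Selmer group with $\QQ_p$-coefficients. By Theorem~\ref{main_thm}, this part lies in the image of the map.
\end{proof}

\begin{rmq}
The argument of section~\ref{alexander_sec} is global, and it inverts $p$. It does not show that the localisation of $c_p$ at $p$ is non-zero. Nor does it bound the power of $p$ dividing the integral class of the cycle, so we do not prove that the groups in the corollary are trivial for almost all $p$.
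\end{rmq}

\end{document}
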